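\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Rev}{\mathrm{REV}}
\newcommand{\SPA}{\mathrm{SPA}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{An Approximate Revenue Formula for\\ Asymmetric First Price Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives an explicit formula that determines the equilibrium revenue of the first-price auction up to absolute constants, for any number of agents with arbitrary independent value distributions. Earlier formulas require symmetric, nearly symmetric, or otherwise special distributions. The same formula holds for the all-pay auction. Revenue equivalence between these two formats therefore survives any amount of asymmetry, up to a constant factor. No such equivalence holds with the second-price auction, but for regular distributions we show that both formats earn at least a constant fraction of its revenue. The proof does not solve for equilibrium. It uses independence to compare each agent with one hypothetical outside bidder.
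\end{abstract}

\section{Introduction}

How much revenue does a first-price auction raise? With i.i.d.\ values, the revenue equivalence theorem answers the question: the first-price, all-pay, and second-price auctions all raise the expected second-highest value \cite{V61,M81}. With asymmetric agents the theorem fails, and either the first-price or the second-price auction can earn more \cite{MR00}. To our knowledge, no general expression has been available even for the order of magnitude of the first-price revenue, and it has not been known whether any two of the three formats stay within a constant factor of each other.

We answer both questions. Let $v_1,\dots,v_n$ be the agents' values. For $t>0$ write
\[
q_i(t)=\Pr[v_i\ge t],\qquad K_{-i}(t)=\sum_{j\ne i}\E\left[\frac{\ind\{v_j\ge t\}}{v_j}\right],
\]
where the fraction is zero if $v_j<t$. Define
\[
S(t)=\min_i\sum_{j\ne i}q_j(t),\qquad
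D(t)=\max_i\,\sup_{V\ge t}\,\min\{q_i(V),\,V K_{-i}(t)\}.
\]
The term $S$ measures the competition that remains when the strongest agent is removed. The term $D$ measures how often one strong agent pays to protect herself against weaker rivals. Our formula is
\[
R=\int_0^\infty T(t)^2\,dt,\qquad\text{where } T(t)=\min\big\{1,\max\{S(t),D(t)\}\big\}.
\]

\begin{theorem}\label{thm:main}
For any number $n\ge2$ of agents with independent nonnegative values, the revenue $\Rev$ of any Bayes-Nash equilibrium without overbidding of the first-price auction or the all-pay auction satisfies
\[
R/150\;\le\;\Rev\;\le\;900\,R.
\]
In particular, the revenues of any two such equilibria, in the same format or in different formats, are within an absolute constant factor.
\end{theorem}

The distributions may be irregular, unbounded, or discrete. Strategies may be mixed, and the tie-breaking rule is arbitrary. We have not optimized the constants, and their best values remain open.

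The second-price revenue $\SPA$, which is the expected second-highest value, can be unboundedly larger or smaller than $R$. Regularity rules out the first possibility.

\begin{theorem}\label{thm:regular}
Suppose in addition that the value distributions are regular.
\begin{enumerate}
\item[(a)] Every equilibrium as in Theorem~\ref{thm:main} has $\Rev\ge\SPA/3750$.
\item[(b)] There is an agent such that, after one independent copy of her is added, every such equilibrium has $\Rev\ge\OPT/(600e)$. Here $\OPT$ is the optimal revenue from the original agents.
\end{enumerate}
\end{theorem}

\subsection{Approach}

Fix an equilibrium. Imagine an outsider with value $t$ who faces the equilibrium bids of all $n$ agents and pays her bid whether or not she wins. Let $\tau(t)$ be the probability that she loses when she best responds. We first show that the revenue is $\int\tau(t)^2\,dt$ up to a factor of two in each direction. It then suffices to express $\tau$ in terms of the value distributions.

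By independence, a real agent's probability of winning differs from the outsider's only by a factor equal to her own bid CDF. So an agent can bid much less aggressively than the outsider only if she herself supplies most of the winning bids in between. At any given level, at most one agent can do this. The other agents behave like the outsider, which accounts for $S$. The exceptional agent raises her bid only as fast as her rivals' probability mass justifies, which accounts for $D$.

\subsection{Structure}

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:prelims} sets up the model. Section~\ref{sec:warmup} relates revenue to the outsider's problem. Section~\ref{sec:values} compares the outsider with the real agents, and Section~\ref{sec:mainproof} uses this comparison to prove Theorem~\ref{thm:main}. Section~\ref{sec:spa} gives the examples involving the second-price auction and proves Theorem~\ref{thm:regular}.

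\section{Related Work}\label{sec:related}

Asymmetric first-price equilibria are known explicitly only in special cases, such as two uniform agents \cite{KZ12}. Perturbation methods approximate the revenue when the distributions are nearly identical \cite{FG03,FGS04}. Maskin and Riley \cite{MR00} and Kirkegaard \cite{K12} rank the first-price and second-price revenues under conditions relating the agents' distributions, mainly for two agents. The two-agent all-pay auction was solved by Amann and Leininger \cite{AL96}, and for arbitrary distributions by Ding \cite{D26}. The weights $1/v_j$ in our formula already appear in that two-agent solution.

Worst-case analysis avoids solving for equilibrium. For regular distributions, Hartline, Hoy, and Taggart \cite{HHT14} show that the first-price auction approximates the optimal revenue when it has monopoly reserves. They also show that both of our formats do so when every agent has a duplicate. Their constants are much better than ours, but their results do not describe the revenue of a general market with no reserves and no duplicates. Fu, Liaw, and Randhawa \cite{FLR19} prove the analogue of Theorem~\ref{thm:regular}(b) for the second-price auction. Under complete information, the all-pay auction earns at least half of the second-highest value \cite{CST15}.

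Our proof adapts three earlier ideas. Hoy, Taggart, and Wang \cite{HTW18} compare the best-response conditions of two agents by using independence to cancel their common rivals. Jin and Lu \cite{JL23} (see also \cite{CJLT26}) attach a surrogate value to each bid using the distribution of the highest bid, and our outsider is an all-pay version of that surrogate. Both ideas were developed for welfare. Finally, Chawla, Hartline, and Sivan \cite{CHS12} prove Lemma~\ref{lem:waste} below for i.i.d.\ agents in the all-pay auction, and our proof of it ends with a correlation inequality, as theirs does.

\section{Technical Preliminaries}\label{sec:prelims}

One item is sold to $n$ risk-neutral agents with independent private values $v_i\ge0$. Each agent submits a bid $b_i\ge0$. A highest bidder wins and pays her bid, and ties are broken by any, possibly random, rule. A loser who bids $b$ pays $L(b)$, where
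\[
L(0)=0,\qquad 0\le L(b')-L(b)\le b'-b\quad\text{for }b\le b'.
\]
The first-price auction has $L=0$ and the all-pay auction has $L(b)=b$. We prove both theorems for every such $L$.

Fix a mixed Bayes-Nash equilibrium with \emph{no overbidding}, meaning that $b_i\le v_i$ almost surely. Let $\Rev$ be its expected total payment, which may be infinite. No overbidding is automatic in the all-pay auction. In the first-price auction it excludes only weakly dominated bids, and it is necessary. With values $1$ and $0$ and ties going to the first agent, both agents bidding $1/2$ is an equilibrium, although $R=0$.

It is convenient to replace bids by atomless \emph{scores}. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:scores}
There are random scores $r_i\ge0$ with continuous CDFs $B_i$, and a continuous, nondecreasing, unbounded function $b(\cdot)$ with $b(0)=0$, such that the following hold. The pairs $(v_i,r_i)$ are independent, and $b_i=b(r_i)$. Almost surely, $r_i$ maximizes $v_ix_i(r)-P_i(r)$ over $r\ge0$, where
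\[
x_i(r)=\prod_{j\ne i}B_j(r),\qquad P_i(r)=b(r)x_i(r)+L(b(r))(1-x_i(r)).
\]
\end{lemma}

The total payment does not depend on how ties are broken. We may therefore treat the agent with the highest score $r^*$ as the winner, and $\Rev=\sum_i\E[P_i(r_i)]$. The CDF of $r^*$ is $B=\prod_iB_i=B_ix_i$, and $B(r^*)$ is uniform on $[0,1]$.

A \emph{type} of agent $i$ is a point $(v,r)$ in the support of $(v_i,r_i)$. By continuity, every type has $b(r)\le v$, and its score is optimal for its value. We will use the following consequences, also proved in the appendix.

\begin{lemma}\label{lem:br}
Let $(v,r)$ be a type of agent $i$. For every $r'\le r$,
\begin{equation}\label{eq:down}
v\,\big(x_i(r)-x_i(r')\big)\ge x_i(r)\,\big(b(r)-b(r')\big).
\end{equation}
For every $c\ge r$ in the support of $r_i$ and every $r'\ge c$,
\begin{equation}\label{eq:up}
\big(v-b(r')\big)\big(x_i(r')-x_i(c)\big)\le b(r')-b(c).
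\end{equation}
\end{lemma}

We also use the one-sided maximal inequality \cite{R32}. If $f\ge0$ is integrable on an interval and $\alpha>0$, then the set of points $z$ such that $f$ has average greater than $\alpha$ on some subinterval $[z,z']$ has measure at most $\alpha^{-1}\int f$.

\section{Warmup: Revenue and the Outsider's Problem}\label{sec:warmup}

We first replace revenue by the expected highest bid $M=\E[b(r^*)]$.

\begin{lemma}\label{lem:waste}
$M\le\Rev\le2M$.
\end{lemma}

\begin{proof}
The winner pays her bid, which gives the first inequality. For the second, define the nondecreasing function
\[
\rho(r)=\inf\{b(r')/B(r') : r'\ge r,\ B(r')>0\}.
\]
We claim that every type $(v,r)$ of agent $i$ has $P_i(r)\le\rho(r)x_i(r)$. Her utility is nonnegative, so this holds if $x_i(r)=0$. Otherwise put $\pi=P_i(r)/x_i(r)\le v$. For $r'\ge r$, optimality of $r$ gives
\[
b(r')\ge P_i(r')\ge P_i(r)+\pi\big(x_i(r')-x_i(r)\big)=\pi x_i(r')\ge\pi B(r').
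\]
Hence $\pi\le\rho(r)$, as claimed. Summing over agents gives $\Rev\le\E[\rho(r^*)]$. Both $\rho$ and $B$ are nondecreasing and $\E[B(r^*)]=1/2$, so Chebyshev's association inequality gives
\[
\E[\rho(r^*)]\le2\,\E[\rho(r^*)B(r^*)]\le2M.\qedhere
\]
\end{proof}

The outsider with value $t\ge0$ has utility
\[
U(t)=\max_{r\ge0}\,\{tB(r)-b(r)\}.
\]
For $t>0$, let $\beta(t)$ be the largest maximizer. Let $y(t)=B(\beta(t))$ be her probability of winning, and put $\tau(t)=1-y(t)$.

Since $B$ is nondecreasing, so are $\beta$ and $y$. Comparing with the score $0$ shows that $b(\beta(t))\le t$. Comparing with any fixed score shows that $y(t)\to1$ as $t\to\infty$. Finally, $U$ is convex with subgradient $y(t)$ at $t$, so $U(t)=\int_0^ty(s)\,ds$.

For $z\in[0,1)$, define the inverse $\varphi(z)=\inf\{t>0:y(t)>z\}$. It is finite and satisfies
\begin{equation}\label{eq:inverse}
z\ge y(t)\ \Rightarrow\ \varphi(z)\ge t,\qquad\qquad z<y(t)\ \Rightarrow\ \varphi(z)\le t.
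\end{equation}
Its integral is
\[
h(z):=\int_0^z\varphi=\int_0^\infty(z-y(t))_+\,dt=\sup_{t\ge0}\,\{tz-U(t)\}.
\]
The last expression shows that
\begin{equation}\label{eq:hull}
b(r)\ge h(B(r))\ \text{ for all }r,\qquad\qquad b(\beta(t))=h(y(t))\ \text{ for all }t>0.
\end{equation}

\begin{lemma}\label{lem:area}
$\frac12\int_0^\infty\tau(t)^2\,dt\le M\le\int_0^\infty\tau(t)^2\,dt$.
\end{lemma}

\begin{proof}
We have $\int_0^1h=\frac12\int_0^\infty\tau(t)^2\,dt$, and $M\ge\int_0^1h$ by \eqref{eq:hull}. It remains to show that $\int_0^1h\ge M/2$. Let $G$ be the CDF of the highest bid, and set
\[
g(z)=\int_{\{c\ge0\,:\,G(c)<1\}}\frac{(z-G(c))_+}{1-G(c)}\,dc.
\]
This function is convex, nondecreasing, and finite on $[0,1)$, and $\int_0^1g=\frac12\int_0^\infty(1-G)=M/2$. Also $g(B(r))\le b(r)$, because the integrand is at most one and vanishes for $c\ge b(r)$.

Let $t\ge0$ be a subgradient of $g$ at $z\in(0,1)$. Then $b(r)\ge g(z)+t(B(r)-z)$ for all $r$, so $U(t)\le tz-g(z)$. Hence $h(z)\ge g(z)$.
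\end{proof}

\paragraph{Discussion:}
These two lemmas give a formula of the desired shape, but $\tau$ still depends on the equilibrium and on the payment rule. The next two sections show that $\tau$ agrees with $T$ up to constant rescalings of its argument and its value.

\section{Value Bounds from the Outsider's Bid}\label{sec:values}

We now compare the real agents with the outsider through the identity $B=B_ix_i$. The first bound says that an agent who outbids the outsider cannot have a much lower value, provided that her score is rarely beaten.

\begin{lemma}\label{lem:above}
If a type $(v,r)$ has $B(r)>y(t)$, then $v\ge tB(r)$.
\end{lemma}

\begin{proof}
Let the type belong to agent $i$, and put $\beta=\beta(t)<r$. By \eqref{eq:down} and the optimality of $\beta$ for the outsider,
\[
v\big(x_i(r)-x_i(\beta)\big)\ge t\,x_i(r)\big(B(r)-B(\beta)\big)\ge t\,x_i(r)B_i(r)\big(x_i(r)-x_i(\beta)\big).
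\]
The middle expression is positive, so we may divide by $x_i(r)-x_i(\beta)$.
\end{proof}

In the other direction, an agent can have a far higher value than the outsider and still bid less. This happens only if she wins most of the auctions that are decided between the two scores.

\begin{lemma}\label{lem:below}
Let $r\le\beta=\beta(t)$, and suppose that agent $i$ has a type with value $v>3t$ and score at most $r$.
\begin{enumerate}
\item[(a)] If $B(r)<B(\beta)$, then $\Pr\big[i\text{ wins}\mid r<r^*\le\beta\big]>1/2$.
\item[(b)] Inequality \eqref{eq:up} holds for this $v$ with $c=\beta$ and every $r'\ge\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the largest point of the support of $r_i$ that is at most $r$. By \eqref{eq:up}, the bound $b(\beta)\le t$, and the optimality of $\beta$,
\begin{equation}\label{eq:compare}
(v-t)\big(x_i(\beta)-x_i(c)\big)\le b(\beta)-b(c)\le t\big(B(\beta)-B(c)\big).
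\end{equation}
Put $\kappa=(v-t)/t>2$. Since $B_i(c)=B_i(r)$, we have $B(r)-B(c)\le x_i(r)-x_i(c)$. Combining this with \eqref{eq:compare} gives
\[
\kappa\big(x_i(\beta)-x_i(r)\big)\le B(\beta)-B(r).
\]
A rival of $i$ wins with a score in $(r,\beta]$ with probability at most $x_i(\beta)-x_i(r)$. This proves (a).

For (b), apply the same argument with $r=\beta$. Then
\[
\kappa\big(x_i(\beta)-x_i(c)\big)\le B(\beta)-B(c)\le x_i(\beta)-x_i(c),
\]
so both differences vanish. By \eqref{eq:compare}, $b(\beta)=b(c)$ as well. Thus \eqref{eq:up} at $c$ is the same inequality as \eqref{eq:up} at $\beta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

We bound $\tau$ in both directions. In each case we estimate the probability mass of rivals with values below a cutoff $u$, and then integrate using $1/v=\int_v^\infty u^{-2}\,du$.

\begin{lemma}\label{lem:lower}
If $t>3s>0$, then $T(t)\le5\tau(s)$.
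\end{lemma}

\begin{proof}
Write $\beta=\beta(s)$ and $\tau=\tau(s)$. We may assume $\tau<1/5$. Put $p_j=1-B_j(\beta)$. Since $(1-\tau)^{-1}=\prod_j(1-p_j)^{-1}\ge1+\sum_jp_j$, we have $\sum_jp_j\le5\tau/4$.

\emph{At most one agent is exceptional.} Call $j$ exceptional if $\Pr[v_j\ge t,\ r_j\le\beta]>0$. Such an agent has a type with value at least $t$ and a score $r$ with $B_j(r)<B_j(\beta)$, and hence $B(r)<B(\beta)$. If two agents were exceptional, we could apply Lemma~\ref{lem:below}(a) to both at the larger of their two scores. Each would then win with conditional probability above $1/2$ given the same event, which is impossible.

Every other agent has $q_j(t)\le p_j$. It follows that $S(t)\le5\tau/4$, and that each term of $D(t)$ with $q_i(V)\le p_i$ is at most $5\tau/4$. Now fix $i$ and $V\ge t$ with $q_i(V)>p_i$. Then $i$ is the exceptional agent, and she has a type with value at least $V$ and score at most $\beta$. It suffices to show that $VK_{-i}(t)\le5\tau$.

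\emph{Her rivals have little mass.} For $u\in[t,V]$, let $N(u)=\sum_{j\ne i}\Pr[t\le v_j\le u]$ and $w=5u/4$. A rival with value in $[t,u]$ is not exceptional, so her score exceeds $\beta$ almost surely. Her score is also at most $\beta(w)$ almost surely. Indeed, by Lemma~\ref{lem:above}, a type with $B(r)>y(w)$ has value greater than $4w/5=u$, and scores above $\beta(w)$ with $B(r)=y(w)>0$ have probability zero. Therefore
\[
N(u)\le\sum_{j\ne i}\big(B_j(\beta(w))-B_j(\beta)\big)\le\frac{x_i(\beta(w))}{x_i(\beta)}-1\le\frac54\big(x_i(\beta(w))-x_i(\beta)\big).
\]
The optimality of $\beta(w)$ gives $b(\beta(w))\le b(\beta)+w\tau\le V/3+V/4$. So Lemma~\ref{lem:below}(b) yields
\[
\frac{5V}{12}\big(x_i(\beta(w))-x_i(\beta)\big)\le b(\beta(w))-b(\beta).
\]
Combining these bounds with \eqref{eq:hull} and \eqref{eq:inverse},
\[
V N(u)\le3\int_{1-\tau}^{y(w)}\varphi(z)\,dz\le3\int_{1-\tau}^1\varphi(z)\,\ind\{\varphi(z)\le5u/4\}\,dz.
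\]

\emph{Integration.} Rival values in $[t,V]$ contribute to $VK_{-i}(t)$ the amount
\[
V\int_t^\infty\frac{N(\min\{u,V\})}{u^2}\,du\le3\int_{1-\tau}^1\varphi(z)\cdot\frac{5}{4\varphi(z)}\,dz=\frac{15\tau}{4}.
\]
Rival values above $V$ contribute at most $\sum_{j\ne i}q_j(t)\le5\tau/4$. The total is at most $5\tau$.
\end{proof}

\begin{lemma}\label{lem:upper}
For every $t>0$, $\tau(t)\le15\,T(t/2)$.
\end{lemma}

\begin{proof}
Write $\beta=\beta(t)$, $\tau=\tau(t)$, and $\theta=\tau/15$. Suppose for a contradiction that $T(t/2)<\theta$. Then $\tau>0$, and both $S(t/2)$ and $D(t/2)$ are below $\theta$.

\emph{High scores come from values of at least $t/2$.} Choose a score $a>\beta$ with $b(a)=b(\beta)+t\tau/2$, and put $z_0=1-\tau/2$. The optimality of $\beta$ gives $B(a)\le z_0$. By \eqref{eq:hull}, and because $\varphi\ge t$ on $[1-\tau,1)$,
\begin{equation}\label{eq:gap}
b(r)-b(a)\ge\int_{z_0}^{B(r)}\varphi\qquad\text{whenever }B(r)\ge z_0.
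\end{equation}
Consider a type $(v,r)$ of any agent $j$ with $r\ge a$. If $x_j(r)>0$, apply \eqref{eq:down} with $r'=\beta$. Since $x_j(r)-x_j(\beta)\le x_j(r)(1-x_j(\beta))\le\tau x_j(r)$, we get $v\ge t/2$. If $x_j(r)=0$, then $\tau=1$, and no overbidding gives $v\ge b(a)\ge t/2$.

\emph{One agent has most of the high scores.} Let $i$ attain the minimum in $S(t/2)$. Then
\begin{equation}\label{eq:few}
\sum_{j\ne i}\Pr[r_j\ge a]<\theta.
\end{equation}
Consequently $x_i(a)>1-\theta$ and $q_i(t/2)\ge\tau/2-\theta>\theta$. Let $V$ be the largest value with $q_i(V)\ge\theta$. Then $V\ge t/2$ and $\Pr[v_i>V]\le\theta$. Since $D(t/2)<\theta$, we must have
\begin{equation}\label{eq:small}
VK_{-i}(t/2)<\theta.
\end{equation}

\emph{Many quantiles are good.} Let $f(z)=\Pr[i\text{ loses}\mid B(r^*)=z]$. By \eqref{eq:few}, $\int_{z_0}^1f<\theta$. Call $z\in(z_0,1)$ good if
\begin{enumerate}
\item[(i)] $z=B(r)$ for some type $(v,r)$ of agent $i$ with $v\le V$, and
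\item[(ii)] the average of $f$ on $[z,z']$ is at most $1/2$ for every $z'\in(z,1]$.
\end{enumerate}
If $B(r^*)>z_0$ violates (i), then almost surely either a rival wins or $v_i>V$. So (i) fails on a set of measure at most $2\theta$. By the maximal inequality, (ii) also fails on a set of measure at most $2\theta$. The set $E$ of good quantiles therefore has measure $|E|\ge\tau/2-4\theta=7\theta/2$.

\emph{Her rivals must have substantial mass.} Let $N(u)=\sum_{j\ne i}\Pr[t/2\le v_j\le u]$. Fix $w>0$ and a good $z<y(w)$, and take the type $(v,r)$ from (i). Then $a<r<\beta(w)$. By (ii), agent $i$ wins with probability at least $1/2$ given $r<r^*\le\beta(w)$. By Lemma~\ref{lem:below}(a), no rival can then have a type with value above $3w$ and score at most $r$. Thus all rival types with scores in $(a,r]$ have values in $[t/2,3w]$, and $x_i(r)-x_i(a)\le N(3w)$.

Applying \eqref{eq:down} with $r'=a$, and then \eqref{eq:gap}, gives
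\[
V N(3w)\ge(1-\theta)\int_{z_0}^z\varphi.
\]
Take the supremum over good $z<y(w)$. By \eqref{eq:inverse}, $\varphi(z)<w$ implies $z<y(w)$, so for every $w>0$,
\[
V N(3w)\ge(1-\theta)\int_E\varphi(z)\,\ind\{\varphi(z)<w\}\,dz.
\]
If there is no good $z<y(w)$, the right side is zero and the inequality is trivial.

\emph{Integration.} Since $0<\varphi<\infty$ on $E$ and $\theta\le1/15$,
\[
VK_{-i}(t/2)=\frac V3\int_0^\infty\frac{N(3w)}{w^2}\,dw\ge\frac{(1-\theta)|E|}{3}\ge\frac{14}{15}\cdot\frac76\,\theta>\theta.
\]
This contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $\tau$ is monotone, so Lemma~\ref{lem:lower} gives $T(t)\le5\tau(t/3)$ for almost every $t$. With Lemmas~\ref{lem:waste} and~\ref{lem:area},
\[
R\le75\int_0^\infty\tau(t)^2\,dt\le150\,M\le150\,\Rev.
\]
In the other direction, Lemma~\ref{lem:upper} gives
\[
\Rev\le2M\le2\int_0^\infty\tau(t)^2\,dt\le450\int_0^\infty T(t/2)^2\,dt=900\,R.\qedhere
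\]
\end{proof}

\section{Comparison with Truthful Auctions}\label{sec:spa}

Two examples show that Theorem~\ref{thm:main} cannot include the second-price auction. In both, agent 1 has value $1$ and wins all ties, and $p\in(0,1)$ is small.
\begin{itemize}
\item Agent 2 has value $1$ with probability $p$, and value $0$ otherwise. Then $\SPA=p$ and $R=p^2$. The first-price auction has an equilibrium in which both bid CDFs equal $(1-p)/(1-b)$ on $[0,p]$. Its revenue is $p^2$.
\item Agent 2 has value $p$ with probability $p$, and value $0$ otherwise. Then $\SPA=p^2$ and $R=p$. The first-price auction has an equilibrium in which agent 1 bids $p$ and agent 2 bids her value. Its revenue is $p$.
\end{itemize}
Lowering agent 2's value has increased the first-price revenue by a factor of $1/p$. The weights $1/v_j$ in the formula capture this effect.

Call a distribution \emph{regular} if it is atomless, is supported on an interval, and the revenue $t\,q(t)$ is a concave function of the sale probability $q(t)$. Concavity and nonnegativity of this curve imply
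\begin{equation}\label{eq:regular}
t\,q(t)\,(1-q(w))\le w\,q(w)\qquad\text{for }0<w\le t.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
(a) It suffices to show that $\SPA\le25R$, and we may assume $R<\infty$. Let $w_0=\sup\{t:T(t)\ge1/4\}$, with $w_0=0$ if the set is empty. Since $T$ is nonincreasing, $R\ge w_0/16$.

Fix $w>w_0$, and let $i$ attain the minimum in $S(w)$. Put $\sigma(t)=\sum_{j\ne i}q_j(t)$, so that $\sigma(w)<1/4$. By \eqref{eq:regular}, $\sigma(t)\le\frac{4w}{3t}\sigma(w)$ for $t\ge w$. Hence
\[
K_{-i}(w)=\int_w^\infty\frac{\sigma(w)-\sigma(u)}{u^2}\,du\ge\frac{\sigma(w)}{3w}.
\]
Let $V$ be the larger of $w$ and the value at which $q_i=1/4$. Then $V\sigma(w)\le3w/4$. This is immediate if $V=w$, and otherwise it follows from $D(w)<1/4$. Also, \eqref{eq:regular} gives $q_i(t)\le V/(3t)$ for $t\ge V$.

The probability that two values are at least $t$ is at most $q_i(t)\sigma(t)+\sigma(t)^2/2$. Using $w\ln(V/w)\le V/e$,
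\begin{align*}
\SPA&\le w+\int_w^V\sigma(t)\,dt+\int_V^\infty\frac{V}{3t}\,\sigma(t)\,dt+\int_w^\infty\frac{\sigma(t)^2}{2}\,dt\\
&\le w+\frac we+\frac w9+\frac w{18}\;<\;\frac{25}{16}\,w.
\end{align*}
Letting $w$ decrease to $w_0$ gives $\SPA\le25R$.

(b) Alaei et al.\ \cite{AHNPY15} show that, for independent regular values, some price $t$ satisfies $t\Pr[\max_iv_i\ge t]\ge\OPT/e$. Let $Q=\sum_iq_i$. If $Q(t)\ge1/2$, put $w=t$. Otherwise choose $w<t$ with $Q(w)=1/2$, in which case \eqref{eq:regular} gives $tQ(t)\le2wQ(w)=w$. Either way, $w\ge\OPT/e$ and $Q(w)\ge1/2$.

Add a copy of an agent who maximizes $q_i(w)$. In the enlarged market, $S(w)$ equals the original $Q(w)$. So $R\ge w/4\ge\OPT/(4e)$ in that market, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHNPY15} S.~Alaei, J.~Hartline, R.~Niazadeh, E.~Pountourakis, and Y.~Yuan. Optimal auctions vs.\ anonymous pricing. \emph{FOCS}, 2015.
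\bibitem{AL96} E.~Amann and W.~Leininger. Asymmetric all-pay auctions with incomplete information: the two-player case. \emph{Games and Economic Behavior}, 1996.
\bibitem{CHS12} S.~Chawla, J.~Hartline, and B.~Sivan. Optimal crowdsourcing contests. \emph{SODA}, 2012.
\bibitem{CJLT26} Z.~Chen, Y.~Jin, P.~Lu, and Z.~G.~Tang. The price of anarchy for first-price auctions: a short proof of the $1-1/e^2$ lower bound. arXiv:2612.20236, 2026.
\bibitem{CST15} G.~Christodoulou, A.~Sgouritsa, and B.~Tang. On the efficiency of all-pay mechanisms. arXiv:1508.01130, 2015.
\bibitem{D26} Y.~Ding. An explicit solution for the two-bidder all-pay auction with arbitrary type distributions. arXiv:2609.14041, 2026.
\bibitem{FG03} G.~Fibich and A.~Gavious. Asymmetric first-price auctions: a perturbation approach. \emph{Mathematics of Operations Research}, 2003.
\bibitem{FGS04} G.~Fibich, A.~Gavious, and A.~Sela. Revenue equivalence in asymmetric auctions. \emph{Journal of Economic Theory}, 2004.
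\bibitem{FLR19} H.~Fu, C.~Liaw, and S.~Randhawa. The Vickrey auction with a single duplicate bidder approximates the optimal revenue. \emph{EC}, 2019.
\bibitem{HHT14} J.~Hartline, D.~Hoy, and S.~Taggart. Price of anarchy for auction revenue. \emph{EC}, 2014.
\bibitem{HTW18} D.~Hoy, S.~Taggart, and Z.~Wang. An improved welfare guarantee for first price auctions. arXiv:1803.06707, 2018.
\bibitem{JL23} Y.~Jin and P.~Lu. First price auction is $1-1/e^2$ efficient. \emph{Journal of the ACM}, 2023.
\bibitem{KZ12} T.~Kaplan and S.~Zamir. Asymmetric first-price auctions with uniform distributions: analytic solutions to the general case. \emph{Economic Theory}, 2012.
\bibitem{K12} R.~Kirkegaard. A mechanism design approach to ranking asymmetric auctions. \emph{Econometrica}, 2012.
\bibitem{MR00} E.~Maskin and J.~Riley. Asymmetric auctions. \emph{Review of Economic Studies}, 2000.
\bibitem{M81} R.~Myerson. Optimal auction design. \emph{Mathematics of Operations Research}, 1981.
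\bibitem{R32} F.~Riesz. Sur un th\'eor\`eme de maximum de MM.\ Hardy et Littlewood. \emph{Journal of the London Mathematical Society}, 1932.
\bibitem{V61} W.~Vickrey. Counterspeculation, auctions, and competitive sealed tenders. \emph{Journal of Finance}, 1961.
\end{thebibliography}

\appendix
\section{Deferred Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:scores}]
An agent with value $v$ who bids $b$ and wins with probability $x$ has utility $(v-b+L(b))x-L(b)$. At equilibrium bids the coefficient $v-b+L(b)$ is nonnegative. Call the agent \emph{eager} when it is positive. Using independent randomness, give agent $i$ a priority $\xi_i$ that is uniform on $(1,2)$ if she is eager and uniform on $(0,1)$ otherwise.

Order the pairs $(b,\xi)\in[0,\infty)\times[0,2]$ lexicographically, and give each pair the score
\[
b+\sum_j\Pr[(b_j,\xi_j)\le(b,\xi)].
\]
This map is nondecreasing and onto $[0,\infty)$, because the priorities fill the jumps caused by atoms of the bids. The bid and each summand are nondecreasing $1$-Lipschitz functions of the score. These functions are $b(\cdot)$ and the $B_j$, and $r_i$ is the score of $(b_i,\xi_i)$.

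It remains to check optimality. Let $X_i(b')$ be the probability that no rival bids above $b'$. Agent $i$ can bid zero or slightly above $b'$, so her equilibrium utility is at least
\[
(v_i-b'+L(b'))_+\,X_i(b')-L(b')
\]
for every $b'$. This is at least the utility of every score whose bid is $b'$. So it suffices to show that her own score gives her the equilibrium utility. This is clear if she is not eager.

If she is eager, taking $b'=b_i$ shows that in equilibrium she wins almost surely whenever nobody bids above her. We must therefore show that $x_i(r_i)=X_i(b_i)$. The difference is at most the probability that some eager rival bids exactly $b_i$ and nobody bids more. That probability is positive for only countably many bids. If $i$ made one of those bids eagerly with positive probability, then two eager agents would tie for the highest bid with positive probability. Both would have to win, which is impossible.
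\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:br}]
For scores $r_1\le r_2$, let $\Delta$ denote the increase from $r_1$ to $r_2$, and abbreviate $\ell(r)=L(b(r))$. Since $P_i=\ell+(b-\ell)x_i$,
\begin{align*}
\Delta P_i&=x_i(r_2)\Delta b+(1-x_i(r_2))\Delta\ell+\big(b(r_1)-\ell(r_1)\big)\Delta x_i\;\ge\;x_i(r_2)\Delta b,\\
\Delta P_i&=x_i(r_1)\Delta b+(1-x_i(r_1))\Delta\ell+\big(b(r_2)-\ell(r_2)\big)\Delta x_i\;\le\;\Delta b+b(r_2)\Delta x_i.
\end{align*}
The first line and the optimality of $r$ give \eqref{eq:down}. By the second line, \eqref{eq:up} follows once we show that
\[
v\big(x_i(r')-x_i(c)\big)\le P_i(r')-P_i(c)\qquad\text{for all }r'\ge c.
\]
This holds for $c=r$. For $c>r$, continuity lets us assume that $c$ is the score of some type $(v',c)$. If $v'\ge v$, the inequality follows from the optimality of $c$ for $v'$. If $v'<v$, adding the optimality conditions of the two types gives $(v'-v)(x_i(c)-x_i(r))\ge0$. Then $x_i(c)=x_i(r)$, and hence $P_i(c)=P_i(r)$. So $c$ is optimal for $v$ as well, and the inequality holds again.
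\end{proof}

\end{document}
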